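\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Def}{Definition}[section]
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Lemma}[Def]{Lemma}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Thm}[Def]{Theorem}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pf}{\noindent\emph{Proof:} }
\newcommand{\epf}{\hfill$\Box$\medskip}

\title{$A_2$-Planar Algebras beyond Index Nine}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a finiteness theorem for spherical $A_2$-$C^*$-planar algebras of index greater than nine. Apart from the planar $A_2$-Temperley-Lieb algebra, which exists at every such index, they all have finite depth, and below any given bound only finitely many indices, principal graphs and fusion categories occur. None of them has index strictly between $9$ and $16\cos^4(\pi/7)=10.54\ldots$. The finiteness theorem holds for $SU(N)$ for every $N\geq 3$.
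\end{abstract}

\section{Introduction}

Evans and Pugh \cite{EP} introduced $A_2$-planar algebras to describe subfactors with an $SU(3)$ structure. Kuperberg's webs \cite{Ku} take the place of Temperley-Lieb diagrams, and index nine takes the place of index four. Below nine the index is quantized, and the examples come from the $SU(3)$ $\mathcal{ADE}$ graphs \cite{Oc,EPcells}. They proposed that this framework be used to explore the continuous regime above nine, and to look for exotic examples comparable to the Haagerup subfactor.

Ordinary subfactors above index four are very plentiful. The indices of finite depth subfactors have accumulation points, and at index six alone there are infinitely many standard invariants of finite depth and infinitely many of infinite depth \cite{BH}. We show that nothing of this kind happens for $SU(3)$.

Our main result is Theorem \ref{main}. Fix $L>9$, and consider all spherical $A_2$-$C^*$-planar algebras with index in $(9,L]$, other than the planar $A_2$-Temperley-Lieb algebras. Then the index takes only finitely many values, and the number of simple objects is finite and uniformly bounded. So the only continuous family in the continuous regime is Temperley-Lieb itself. At bounded index there is no infinite series like the $\mathcal{A}$ and $\mathcal{D}$ graphs, and there is an explicit gap above nine. The finiteness statement is proved for $SU(N)$, for all $N\geq3$. We do not decide here which of the permitted values are attained.

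\section{Preliminaries}

\subsection{Background and outline}

The closest earlier result is Arano's theorem that the representation category of $SU_q(N)$ has property (T) for $N\geq3$ and $0<q<1$ \cite{Ar1,Ar2}, see also \cite{PV}. Arano used it to restrict the unitary fiber functors on $\mathrm{Rep}\,SU_q(3)$ \cite[Prop.~8.10]{Ar1}. Property (T) does not by itself limit the quotients of a category. A Kazhdan group may have uncountably many infinite quotients and infinitely many finite ones.

In Section \ref{sec:gap} we derive the explicit form of the spectral gap that we need. The method is Garland's \cite{Ga}, and a criterion of this type for tensor categories is due to Vaes and Valvekens \cite{VV}.

In Section \ref{sec:index} we apply the gap to the Galois conjugates of the index, and find that the finite depth indices are discrete. Cyclotomic integrality \cite{ENO} was used as an obstruction for subfactors in \cite{AY,CMS}. Our argument combines Loxton's theorem \cite{Lo} with equidistribution of torsion points, as is done in \cite{BDKM}.

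In Section \ref{sec:depth} we show that the depth is always finite. The plan is that of Margulis' normal subgroup theorem \cite{Ma}: a proper quotient is amenable, and so is finite by the gap. We use the duality of Neshveyev and Yamashita \cite{NY1}. Our use of natural transformations is inspired by their Poisson boundary \cite{NY2}.

In Section \ref{sec:FS} we use the formula of Ng and Schauenburg \cite{NS} for Frobenius-Schur indicators to show that finite depth examples cannot approximate Temperley-Lieb. A compactness argument in Section \ref{sec:main} completes the proof.

\subsection{$A_{N-1}$-categories}

Throughout, $N\geq3$ and $0<q<1$. We write $[n]=(q^n-q^{-n})/(q-q^{-1})$, $\delta=[2]$ and $\alpha=[N]>N$. The \textbf{index} is $\alpha^2$, and it determines $q$.

Let $K=SU_q(N)$ and $\C=\mathrm{Rep}\,K$; see \cite{NT}. Let $V$ be the defining representation, with standard solutions $R:\one\to\overline V\otimes V$ and $\overline R:\one\to V\otimes\overline V$ of the conjugate equations. Let $\Lambda\subset V\otimes V$ be the exterior square, of dimension $[N][N-1]/\delta$. The Hecke generator $U$ is $\delta$ times the projection onto $\Lambda$, and both of its partial traces equal $[N-1]$. Rotating $U$ by one string gives a morphism $J:\overline V\otimes V\to V\otimes\overline V$, which satisfies the square relation
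\begin{equation}\label{square}
J^*J=1+[N-2]RR^*,\qquad JJ^*=1+[N-2]\overline R\,\overline R^* .
\end{equation}
For $N=3$ this is the relation K3 of \cite{EP}. For general $N$ see \cite{MOY}.

\begin{Def}\label{def}
An \textbf{$A_{N-1}$-category} is a $C^*$-tensor category $\D$, closed under direct sums and subobjects, which contains $\C$ as a tensor subcategory (not necessarily full) and has the following properties.
\begin{itemize}
\item[(a)] Every object of $\D$ is a subobject of an object of $\C$.
\item[(b)] For some $r$ dividing $N$, the unit is a sum of simple objects $\one_a$, $a\in\mathbb{Z}/r$, and $\one_a\otimes V=V\otimes\one_{a+1}$ as subobjects of $V$.
\item[(c)] Let $\tau$ be the uniform state on $\End_\D(\one)=\mathbb{C}^r$. For $W\in\C$ and $T\in\End_\D(W)$, the left and right traces of $T$, formed with the standard solutions in $\C$, have the same value under $\tau$.
\end{itemize}
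We call $\D$ \textbf{Temperley-Lieb} if $\Hom_\D(\one,W)=0$ for every non-trivial irreducible $W\in\C$. We call $\D$ \textbf{finite} if it has finitely many simple objects up to isomorphism.
\end{Def}

The case $r=1$ is that of a dominant unitary tensor functor on $\C$ which preserves dimensions. By Kuperberg's theorem \cite{Ku}, $A_2$ webs modulo K1--K3 are the intertwiners between tensor words in $V$ and $\overline V$. Hence a spherical $A_2$-$C^*$-planar algebra $P$ with $\delta>2$, in the sense of \cite{EP}, gives an $A_2$-category with $r=3$. The summands $\one_a$ are the three colours, and $P^{\overline a}_\sigma$ is the space of morphisms from $\one_a$ to the word $\sigma$. This category is Temperley-Lieb exactly when $P=PTL$. We say that $P$ has finite depth when it is finite.

Let $I$ be the set of simple objects of $\D$ up to isomorphism. Let $\Tr$ be $r$ times the trace in (c), let $\tr$ be its normalization on a given object, and put $\|a\|_2^2=\tr(a^*a)$. For $Y\in I$, the number $d(Y)=\Tr(1_Y)\geq1$ is the dimension of $Y$. For $W\in\C$ we write $d(W)$ for the dimension in $\C$, and put
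$$\Delta_W(Y,X)=\dim\Hom_\D(X,W\otimes Y),\qquad X,Y\in I.$$
Then $\Delta_Wd=d(W)d$ and $\Delta_W^T=\Delta_{\overline W}$, and these matrices commute. The \textbf{McKay graph} of $\D$ is the graph with adjacency matrix $\Delta_V$. It has $r$ strongly connected components, indexed by the right-hand colour. If one is finite then all are, as one sees by tensoring with $V$ on the right.

\section{The spectrum of the McKay graph}\label{sec:gap}

Give $I$ the measure $d^2$. A function $f$ on $I$ defines a natural endomorphism $\widehat f_X$ of each $X\in\D$, which acts by $f(Y)$ on the $Y$-isotypic part. For $W\in\C$ put
$$(A_Wf)(Y)=\tr(\widehat f_{W\otimes Y}).$$
This is a Markov operator preserving $d^2$. The unitary $f\mapsto df$ from $\ell^2(I,d^2)$ to $\ell^2(I)$ carries $A_W$ to $\Delta_W/d(W)$. So the $A_W$ are commuting normal contractions. Inner products are linear in the first variable.

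\begin{Lemma}\label{link}
Let $W_1,W_2,W_3\in\C$ be irreducible, and let $w:W_3\to W_2\otimes W_1$ be an isometry in $\C$. For $Y\in I$ define
$$\Phi:\End_\D(W_1\otimes Y)\to\End_\D(W_3\otimes Y),\qquad \Phi(a)=(w^*\otimes1)(1\otimes a)(w\otimes1).$$
Suppose that $\|\Phi(a)\|_2\leq\kappa\|a\|_2$ for all $Y$ and all $a$ with $\tr(a)=0$. Then each point $(\lambda_1,\lambda_2,\lambda_3)$ of the joint spectrum of the operators $A_i=A_{W_i}$ satisfies
$$|\overline{\lambda_2}-\lambda_1\overline{\lambda_3}|\leq\kappa\,(1-|\lambda_1|^2)^{1/2}(1-|\lambda_3|^2)^{1/2}.$$
\end{Lemma}
\pf
Let $f$ be finitely supported, and put $a_Y=\widehat f_{W_1\otimes Y}$ and $b_Y=\widehat f_{W_3\otimes Y}$. We first show that
\begin{equation}\label{triangle}
\sum_Yd(Y)^2\,\tr\big(b_Y^*\Phi(a_Y)\big)=\langle f,A_2f\rangle .
\end{equation}
Write $a_Y=\sum_{X,v}f(X)vv^*$, where $v$ runs over an orthonormal basis of isometries $X\to W_1\otimes Y$. By naturality,
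$$\Tr\big(b_Y^*\Phi(vv^*)\big)=\Tr\Big(\widehat f_{W_2\otimes X}^{\;*}\,(1\otimes v^*)(ww^*\otimes1_Y)(1\otimes v)\Big).$$
For fixed $X$, the Frobenius transposes of the $v$ decompose $\overline{W_1}\otimes X$. Therefore
$$\sum_{Y,v}d(Y)(1\otimes v^*)(ww^*\otimes1_Y)(1\otimes v)$$
is $d(X)$ times the right partial trace of $ww^*$, tensored with $1_X$. That partial trace is the scalar $d(W_3)/d(W_2)$. Dividing by $d(W_3)$ and summing against $f(X)$ gives (\ref{triangle}).

The map $\Phi$ is unital and preserves $\tr$, so
$$\big|\tr(b_Y^*\Phi(a_Y))-\tr(a_Y)\overline{\tr(b_Y)}\big|\leq\kappa\,\|a_Y-\tr(a_Y)\|_2\,\|b_Y-\tr(b_Y)\|_2 .$$
Summing over $Y$ and using the Cauchy-Schwarz inequality,
$$|\langle f,A_2f\rangle-\langle A_1f,A_3f\rangle|\leq\kappa\,(\|f\|^2-\|A_1f\|^2)^{1/2}(\|f\|^2-\|A_3f\|^2)^{1/2}.$$
Now apply this to joint approximate eigenvectors.
\epf

\begin{Prop}\label{gap}
Put $c(q)^2=2[N-2]\big/\big(\delta([N-1]-1)\big)$. Then $c(q)<1$, and the following hold in any $A_{N-1}$-category $\D$.
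\begin{itemize}
\item[(i)] Each $\lambda$ in the spectrum of $A_V$ has $|\lambda|=1$ or $|\lambda|\leq c(q)$.
\item[(ii)] If $\|A_V\|=1$ then $\D$ is finite.
\item[(iii)] If $N=3$, each real point of the spectrum of $\Delta_V$ other than $\alpha$ lies in $[1-\delta,1+\delta]$.
\end{itemize}
\end{Prop}
\pf
Since $\delta[N-1]=[N]+[N-2]$, the inequality $c(q)<1$ is equivalent to $q+q^{-1}<q^{N-1}+q^{1-N}$, which holds.

We use Lemma \ref{link} twice. Let $a\in\End_\D(V\otimes Y)$ have $\tr(a)=0$. Its left partial trace vanishes, because $Y$ is simple.

First take $(W_1,W_2,W_3)=(V,\overline\Lambda,\overline V)$. Under Frobenius reciprocity $a$ becomes a morphism $Y\to\overline V\otimes V\otimes Y$ killed by $R^*\otimes1$, and $\Phi$ becomes composition with $[N-1]^{-1}J\otimes1$. By (\ref{square}) we may take $\kappa=\kappa_1=1/[N-1]$.

Next take $(W_1,W_2,W_3)=(V,V,\Lambda)$, so that $ww^*=U/\delta$. Resolving the square formed by the two copies of $U$ gives
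$$\Tr\big((U\otimes1)(1\otimes a^*)(U\otimes1)(1\otimes a)\big)=[N-2]\,\Tr(a^*a),$$
since the other term involves the partial trace of $a$. So we may take $\kappa=\kappa_2$, where $\kappa_2^2=[N-2][N]/(\delta^2d(\Lambda))=[N-2]/(\delta[N-1])$.

For $(\lambda,\mu)$ in the joint spectrum of $(A_V,A_\Lambda)$ we obtain
\begin{equation}\label{two}
|\mu-\lambda^2|\leq\kappa_1(1-|\lambda|^2),\qquad|\overline\lambda-\lambda\overline\mu|^2\leq\kappa_2^2(1-|\lambda|^2)(1-|\mu|^2).
\end{equation}
Suppose $|\lambda|<1$. The first inequality gives $1-|\mu|\geq(1-\kappa_1)(1-|\lambda|^2)>0$. The second gives $|\lambda|^2(1-|\mu|)\leq2\kappa_2^2(1-|\lambda|^2)$. Hence $|\lambda|^2\leq2\kappa_2^2/(1-\kappa_1)=c(q)^2$, which is (i).

If $\|A_V\|=1$, then by (i) the spectral subspace of the unit circle contains some $f\neq0$. Thus $\|A_V^nf\|=\|f\|$ for all $n$. By the equality case of Jensen's inequality, $f$ is constant on the simple summands of $V^{\otimes n}\otimes Y$, for each $n$ and $Y$. Choose $Y$ with $f(Y)\neq0$. As $\one\subset V^{\otimes N}$, the function $f$ equals $f(Y)$ on every summand of every $V^{\otimes jN}\otimes Y$. There are only finitely many of these, because $f$ is square summable and $d\geq1$. So the component of $Y$ is finite, which proves (ii).

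For $N=3$ we have $\mu=\overline\lambda$. For real $\lambda\neq1$, the first inequality in (\ref{two}) reads $\delta|\lambda|\leq1+\lambda$. Multiplying the resulting bounds on $\lambda$ by $\alpha=\delta^2-1$ gives (iii).
\epf

\section{Values of the index}\label{sec:index}

Let $E$ be a number field of degree $h$, and let $\theta$ be a root of unity of order $n$. Write $\mathrm{av}_E(\theta)$ for the average of the conjugates of $\theta$ over $E$. With $\phi$ denoting Euler's function, we have
\begin{equation}\label{gauss}
|\mathrm{av}_E(\theta)|\leq h\sqrt n/\phi(n)\longrightarrow0\qquad(n\to\infty).
\end{equation}
Indeed, the conjugates are the $\theta^a$ with $a$ in a subgroup $G\subset(\mathbb{Z}/n)^\times$ of index at most $h$. We have $\sum_{b\bmod n}|\sum_{a\in G}\theta^{ab}|^2=n|G|$, and the terms with $b\in G$ are all equal.

\begin{Lemma}\label{loxton}
Let $x_0>0$, and let $g$ be a continuous function on $(x_0,\infty)$ with $g(x)<x$. For each $L$, there are only finitely many real cyclotomic integers $\beta\in(x_0,L]$ all of whose other conjugates lie in $[0,g(\beta)]$.
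\end{Lemma}
\pf
Suppose that $\beta_1,\beta_2,\ldots$ are distinct such numbers. By Loxton's theorem \cite{Lo}, a cyclotomic integer whose conjugates all have modulus at most $L$ is a sum of a number of roots of unity bounded in terms of $L$. Passing to a subsequence, we have $\beta_n=f(\zeta_n)$, where $\zeta_n\in\mathbb{T}^m$ is a torsion point and $f(x)=x_1+\cdots+x_m$.

By a diagonal argument we may assume that, for each character $\chi$ of $\mathbb{T}^m$, the order of $\chi(\zeta_n)$ either is bounded or tends to infinity. The characters of the first kind form a saturated subgroup $\Gamma\subset\mathbb{Z}^m$. We may also assume that $\chi(\zeta_n)$ is independent of $n$ for $\chi\in\Gamma$. These values generate a number field $E$, and they define a coset $\mathcal T$ of a connected subtorus.

The orbit of $\zeta_n$ under $\mathrm{Gal}(\overline{\mathbb{Q}}/E)$ lies in $\mathcal T$. By (\ref{gauss}) and Weyl's criterion, these orbits become equidistributed in $\mathcal T$. The function $f$ is real on them, so $f(\mathcal T)$ is a real interval $[a,b]$. It contains every $\beta_n$, so $a<b$ and $b>x_0$.

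Each open subinterval of $[a,b]$ contains a conjugate of $\beta_n$ for all large $n$. Since $\beta_n$ is the largest of its conjugates, $\beta_n\to b$, and so $g(\beta_n)\to g(b)<b$. Take two disjoint open subintervals lying above $(g(b)+b)/2$. For large $n$ they contain two different conjugates of $\beta_n$, both greater than $g(\beta_n)$. This is a contradiction.
\epf

\begin{Prop}\label{discrete}
For each $L$, finite $A_{N-1}$-categories exist for only finitely many indices in $(N^2,L]$. If $N=3$ and such a category exists, then $\alpha=4\cos^2(\pi/7)$, or $\alpha=(3+\sqrt{13})/2$, or $\alpha\geq109/33$.
\end{Prop}
\pf
If $\D$ is finite, then $\D_0=\one_0\otimes\D\otimes\one_0$ is a unitary fusion category. The index $\beta=\alpha^2$ is the dimension of its object $\one_0\otimes V\otimes\overline V$, and so is a cyclotomic integer \cite[Cor.~8.53]{ENO}.

Let $\beta'\neq\beta$ be a conjugate of $\beta$. It is an eigenvalue of the integer matrix $\Delta_V\Delta_V^T$, so $\beta'\geq0$. It is also the square of a conjugate of $\alpha$, that is, of an eigenvalue of $\Delta_V$. By Proposition \ref{gap}(i), $\beta'\leq c(q)^2\beta$. Lemma \ref{loxton} now applies, with $x_0=N^2$ and $g(\beta)=c(q)^2\beta$.

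Let $N=3$. Then $\alpha^3$ is also a dimension in $\D_0$, so $\alpha$ is a real cyclotomic integer. By Proposition \ref{gap}(iii), the other conjugates of $x=\alpha-1>2$ have modulus at most $\delta=\sqrt{x+2}<x$. By \cite[Theorem 1.0.5]{CMS}, if the largest modulus of the conjugates of a real cyclotomic integer lies in $(2,76/33)$, then it is one of
$$\frac{\sqrt3+\sqrt7}2,\qquad\sqrt5,\qquad\frac{1+\sqrt5}{\sqrt2},\qquad1+2\cos\frac{2\pi}7,\qquad\frac{1+\sqrt{13}}2 .$$
The first three are conjugate to their negatives, so they cannot equal $x$.
\epf

\section{Finite depth}\label{sec:depth}

\subsection{The Yetter-Drinfeld algebra of $\D$}

Let $\cO\subset C(K)$ be the Hopf $*$-algebra of matrix coefficients, with antipode $S$ and counit $\varepsilon$. Let $u=(u_{jl})$ be the unitary corepresentation $V$. The $u_{jl}$ generate $\cO$ as an algebra, and so do the $u_{jl}^*$. We use the standard relations
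\begin{equation}\label{frt}
u_{jl}u_{jl'}=qu_{jl'}u_{jl},\quad u_{jl}u_{j'l}=qu_{j'l}u_{jl},\quad[u_{jl},u_{j'l'}]=(q-q^{-1})u_{jl'}u_{j'l},
\end{equation}
for $j<j'$ and $l<l'$.

By \cite[Theorem 2.1]{NY1} and its proof, $\D$ is described by a unital $*$-algebra $\B$. This algebra has a coaction $b\mapsto b_{(1)}\otimes b_{(2)}\in\cO\otimes\B$ and an $\cO$-module algebra structure $\rhd$, which satisfy
\begin{align}
(x\rhd b)_{(1)}\otimes(x\rhd b)_{(2)}&=x_{(1)}b_{(1)}S(x_{(3)})\otimes(x_{(2)}\rhd b_{(2)}),\label{YD}\\
ab&=b_{(2)}\big(S^{-1}(b_{(1)})\rhd a\big).\label{BC}
\end{align}
For $W\in\C$, with Hilbert space $H_W$ and matrix coefficients $w_{jl}$, the formula $\gamma_W(b)=(w_{jl}\rhd b)_{j,l}$ defines a unital $*$-homomorphism $\B\to B(H_W)\otimes\B$. The description of $\D$ is as follows.
\begin{itemize}
\item $\Hom_\D(W,W')$ is the space of $K$-invariant elements of $B(H_W,H_{W'})\otimes\B$. The morphisms of $\C$ are those with scalar entries.
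\item $T\otimes1_W$ is obtained by inserting the identity of $H_W$, and $1_W\otimes T$ is obtained by applying $\gamma_W$ to the entries of $T$.
\item $\B$ is spanned by the entries of the morphisms $\one\to W$. Its isotypic components are finite-dimensional, and $\B^K=\End_\D(\one)$.
\end{itemize}
In particular $\D$ is Temperley-Lieb if and only if $\B=\B^K$.

Let $\varphi$ be the faithful $K$-invariant state on $\B$ extending $\tau$. Let $(\mathcal H,\Omega)$ be its GNS space, and let $M=\B''$.

\begin{Lemma}\label{inv}
We have $\varphi(x\rhd b)=\varepsilon(x)\varphi(b)$. The formula $\pi(x)b\Omega=(x\rhd b)\Omega$ defines a $*$-representation of $C(K)$, and $\Omega$ is separating for $M$.
\end{Lemma}
\pf
The right trace only involves the matrix leg of a morphism. Hence $\id\otimes\varphi$ is the orthogonal projection of $\Hom_\D$ onto $\Hom_\C$. Let $X,W\in\C$ and $\sigma\in\Hom_\D(\one,X)$, and put $\sigma_0=(\id\otimes\varphi)(\sigma)$. Given $f\in\Hom_\C(W,W\otimes X)$, let $f'\in\Hom_\C(\one,X)$ be its left partial trace. By Definition \ref{def}(c),
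$$\Tr\big(f^*(1_W\otimes(\sigma-\sigma_0))\big)=\Tr\big(f'^*(\sigma-\sigma_0)\big)=0 .$$
So $(\id\otimes\varphi)(1_W\otimes\sigma)=1_W\otimes\sigma_0$, which is the first claim.

As $\gamma_W$ is a $*$-homomorphism, it follows that the matrix $(\pi(w_{jl}))$ is isometric. It has inverse $(\pi(Sw_{jl}))$, so it is unitary, and $\pi$ is a $*$-representation. By (\ref{BC}), right multiplication by an element of $\B$ is bounded. Thus $\Omega$ is cyclic for $M'$.
\epf

A functional $f$ on $\cO$ acts on $\B$ by $f\cdot b=f(b_{(1)})b_{(2)}$. Fix a simple root $i\in\{1,\ldots,N-1\}$. Let $e$ be either of its two Chevalley generators, in the symmetric normalization
$$e(xy)=e(x)k^{-1}(y)+k(x)e(y).$$
Here $k$ is a character of $\cO$, diagonal on $u$, with $k(u_{ii})=k(u_{i+1,i+1})^{-1}=q^{\pm1/2}$ and $k(u_{jj})=1$ otherwise. The matrix $e(u)$ has a single non-zero entry, at $(i,i+1)$ or $(i+1,i)$, and $e\circ S$ is a non-zero multiple of $e$. For a corepresentation $w$ written in a weight basis, put $k_j=k(w_{jj})$. Then (\ref{YD}) gives
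\begin{equation}\label{deriv}
\begin{split}
e\cdot(w_{jl}\rhd b)={}&k_jk_l\,w_{jl}\rhd(e\cdot b)+k_l\sum_pe(w_{jp})\,w_{pl}\rhd(k^{-1}\cdot b)\\
&+k_j\sum_pe(Sw_{pl})\,w_{jp}\rhd(k\cdot b).
\end{split}
\end{equation}

\subsection{Averaging along a wall}

In this subsection $t$ is either $u_{NN}$ or $u_{11}^*$, and $T=\pi(t)$. The powers of $t$ play the part of translations along a wall of the Weyl chamber. The first lemma is a form of Mautner's phenomenon.

\begin{Lemma}\label{erg}
The only vectors fixed by $T$, or by $T^*$, are the multiples of $\Omega$.
\end{Lemma}
\pf
A contraction and its adjoint have the same fixed space. Call it $\mathcal F$. Let $i_0=N-1$ if $t=u_{NN}$, and $i_0=1$ otherwise. Let $e$ and $k$ belong to the root $i_0$. Choose $s\in\{t,t^*\}$ so that $k(s)^2=q$. Then $s=w_{vv}$ is a diagonal entry of a unitary corepresentation $w$, namely $u$ or its conjugate.

Let $b$ be a weight vector and put $b_n=s^n\rhd b$. These vectors all have the same weight. Unitarity of $w$ and of its conjugate shows that, for $p\neq v$, the norms in $\mathcal H$ of $w_{pv}\rhd b_n$ and $w_{vp}\rhd b_n$ are at most a constant times $(\|b_n\|^2-\|b_{n+1}\|^2)^{1/2}$. So (\ref{deriv}) gives
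$$\|e\cdot b_{n+1}\|\leq q\,\|e\cdot b_n\|+C\big(\|b_n\|^2-\|b_{n+1}\|^2\big)^{1/2}.$$
The last term tends to zero, and therefore $\|e\cdot b_n\|\to0$.

By the mean ergodic theorem, the Ces\`aro means of the $b_n$ converge to the projection of $b$ onto $\mathcal F$. Project $\mathcal F$ onto an isotypic component of $\B$. This component is finite-dimensional, so the image is killed by both generators for $i_0$. By (\ref{deriv}), $\pi(s)$ commutes with the generators for all the other simple roots. Hence the image is a submodule. For a non-trivial component it must then be zero.

Thus $\mathcal F\subset\B^K\Omega$. By Definition \ref{def}(b), $s$ permutes the minimal projections of $\B^K$ cyclically. So $\mathcal F=\mathbb{C}\Omega$.
\epf

\begin{Lemma}\label{comm}
We have $\|(1-t^*t)^{1/2}t^m\|=O(q^m)$, and for each $x\in\cO$,
$$\epsilon_m(x):=\sup_{n\geq0}\|xt^{m+n}-t^nxt^m\|\longrightarrow0\qquad(m\to\infty).$$
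\end{Lemma}
\pf
Let $t=u_{NN}$. By (\ref{frt}), $\|u_{jN}t^m\|\leq q^m$ and $\|u_{Nj}t^m\|\leq q^m$ for $j<N$. Since $1-t^*t=\sum_{j<N}u_{jN}^*u_{jN}$, the first claim follows. It also follows that $\|[x,t]t^m\|=O(q^m)$ for each generator $x=u_{jl}$. By telescoping, $\epsilon_m(x)=O(q^m)$. For a product, the chain
$$xy\,t^{m+m'+n},\qquad x\,t^{m+n}y\,t^{m'},\qquad t^nx\,t^my\,t^{m'},\qquad t^nxy\,t^{m+m'}$$
shows that $\epsilon_{m+m'}(xy)\leq2\|x\|\epsilon_{m'}(y)+\|y\|\epsilon_m(x)$. So the claim holds on all of $\cO$. For $t=u_{11}^*$, use the generators $u_{jl}^*$ and the adjoints of the relations (\ref{frt}).
\epf

For $\xi\in\mathcal H$ define $D(\xi)\geq0$ by $D(\xi)^2=\|\xi\|^2-\lim_n\|T^n\xi\|^2$. By Lemma \ref{comm},
\begin{equation}\label{deep}
D(T^m\xi)\leq Cq^m\|\xi\|.
\end{equation}

\begin{Lemma}\label{mix}
If $b\in M$ or $b\in M'$, and $\xi,\zeta\in\mathcal H$, then
$$\limsup_{p\to\infty}\Big|\frac1p\sum_{n<p}\langle bT^n\xi,T^n\zeta\rangle-\langle b\Omega,\Omega\rangle\langle\xi,\zeta\rangle\Big|\leq\|b\|\,D(\xi)D(\zeta).$$
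\end{Lemma}
\pf
Write $x=t^*=w_{vv}$, with $w$ equal to $u$ or its conjugate. Define
\begin{align*}
\Psi(b)&=\pi(x_{(1)})\,b\,\pi(Sx_{(2)})=\textstyle\sum_j\pi(w_{vj})\,b\,\pi(w_{vj})^*&&\text{on }M,\\
\Psi(b)&=\pi(x_{(2)})\,b\,\pi(S^{-1}x_{(1)})=\textstyle\sum_jc_j\,\pi(w_{jv})\,b\,\pi(w_{jv})^*&&\text{on }M'.
\end{align*}
Here $S^{-2}(w_{vj})=c_jw_{vj}$, so $c_j>0$ and $c_v=1$. The first map equals $x\rhd\cdot$ on $\B$, and so preserves $M$. The second preserves $M'$. Indeed $\pi(z)a=(z_{(1)}\rhd a)\pi(z_{(2)})$ for $z\in\cO$ and $a\in\B$, so for $b\in M'$,
$$\Psi(b)a=\big(x_{(3)}S^{-1}(x_{(2)})\rhd a\big)\,\pi(x_{(4)})\,b\,\pi(S^{-1}x_{(1)})=a\Psi(b).$$

In both cases $\Psi$ is unital and completely positive, and $\Psi(b)\Omega=T^*b\Omega$. The vector $\Omega$ is separating for both algebras. By Lemma \ref{erg}, the Ces\`aro means of the $\Psi^n(b)$ therefore converge strongly to $\langle b\Omega,\Omega\rangle1$.

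The term $j=v$ of $\Psi(b)$ is $T^*bT$. So $b\mapsto\Psi^n(b)-T^{*n}bT^n$ is completely positive, and it sends $1$ to $1-T^{*n}T^n$. The Cauchy-Schwarz inequality gives
$$|\langle(\Psi^n(b)-T^{*n}bT^n)\xi,\zeta\rangle|\leq\|b\|D(\xi)D(\zeta),$$
and the lemma follows.
\epf

\subsection{Amenability of proper quotients}

We recall Soibelman's description of the irreducible representations of $C(K)$ \cite{KS}. Define operators on $\ell^2(\mathbb{N})$ by $ae_n=(1-q^{2n})^{1/2}e_{n-1}$ and $ce_n=q^ne_n$. Let $\pi_i$ be the representation for which $\pi_i(u)$ is the identity matrix, except for the block $\left(\begin{smallmatrix}a&-qc\\c&a^*\end{smallmatrix}\right)$ in rows and columns $i,i+1$. Every irreducible representation has the form $\pi_{i_1}\otimes\cdots\otimes\pi_{i_n}\otimes\chi$, where $\chi$ is a point of the maximal torus. Each $\pi_j$ weakly contains the counit. So such a representation weakly contains $\pi_i\otimes\chi$ whenever $i$ is among $i_1,\ldots,i_n$.

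\begin{Lemma}\label{cells}
If $\B\neq\B^K$, then for every $i$ the representation $\pi$ weakly contains $\pi_i\otimes\chi$ for some $\chi$.
\end{Lemma}
\pf
Suppose this fails for $i$. Then $\pi(u_{jl})=0$ whenever exactly one of $j,l$ is at most $i$. Apply (\ref{deriv}) with $w=u$ and $l=i+1$, using the generator $e$ with $e(u_{i,i+1})\neq0$.

For $j<i$ we get $\pi(u_{ji})=0$. So $\pi(u_{ii})$ is the only non-zero entry in its column, and is an isometry. For $j=i$ we get
$$u_{i+1,i+1}\rhd b=C\,u_{ii}\rhd(k^2\cdot b)$$
for a constant $C$, and taking $b=1$ shows that $C=1$. Since $\pi(u_{i+1,i+1})$ is a contraction, all eigenvalues of $k^2$ on $\B$ are at most $1$. The set of weights of $\B$ is invariant under the Weyl group, so it is $\{0\}$. Hence $\B=\B^K$.
\epf

\begin{Prop}\label{scalar}
Suppose $\B\neq\B^K$. If $y\in M_N(\mathbb{C})\otimes M$ commutes with $\gamma_V(\B)$, then $y_0=(\id\otimes\varphi)(y)$ is a scalar matrix.
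\end{Prop}
\pf
Let $\mathbf u=(\pi(u_{jl}))$, a unitary on $\mathbb{C}^N\otimes\mathcal H$. Since $\gamma_V(b)=\mathbf u(1\otimes b)\mathbf u^*$, the operator $y'=\mathbf u^*y\mathbf u$ lies in $M_N(\mathbb{C})\otimes M'$. As $\mathbf u$ fixes $\mathbb{C}^N\otimes\Omega$ pointwise, the compression of $y'$ to this subspace is also $y_0$.

Write $T$ for $1\otimes T$. For unit vectors $\xi,\zeta$ we have
$$\langle y\mathbf uT^{m+n}\xi,T^{m+n}\zeta\rangle=\langle y'T^{m+n}\xi,\mathbf u^*T^{m+n}\zeta\rangle .$$
By Lemma \ref{comm},
$$\langle yT^n(\mathbf uT^m\xi),T^n(T^m\zeta)\rangle=\langle y'T^n(T^m\xi),T^n(\mathbf u^*T^m\zeta)\rangle+o(1)$$
as $m\to\infty$, uniformly in $n$, $\xi$ and $\zeta$. Average over $n$, and apply Lemma \ref{mix} and (\ref{deep}) to the matrix entries on each side. This gives
$$\|T^{*m}(y_0\mathbf u-\mathbf uy_0)T^m\|\longrightarrow0 .$$
Consequently $y_0$ commutes with $\varpi(u)$, for every representation $\varpi$ which is weakly contained in $\pi$ and for which $\varpi(t)$ is unitary.

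Fix $i$, and take $\varpi=\pi_i\otimes\chi$ from Lemma \ref{cells}. Since $N\geq3$, at least one of $\varpi(u_{NN})$ and $\varpi(u_{11}^*)$ is a unitary scalar, and we choose $t$ accordingly. The operators $1,a,a^*,c$ are linearly independent. So $y_0$ commutes with the matrix units $e_{ii}$ and $e_{i+1,i+1}$, and with a combination of $e_{i,i+1}$ and $e_{i+1,i}$ having non-zero coefficients. This holds for all $i$, so $y_0$ is scalar.
\epf

\begin{Thm}\label{NST}
An $A_{N-1}$-category which is not Temperley-Lieb is finite.
\end{Thm}
\pf
By Proposition \ref{gap}(ii), it suffices to derive a contradiction from $\|A_V\|<1$. For a probability measure $\nu$ on $I$, define probability measures on $I\times I$ by
$$\nu^+(Y,X)=\nu(Y)\frac{\Delta_V(Y,X)d(X)}{\alpha\,d(Y)},\qquad\nu^-(Y,X)=\nu(X)\frac{\Delta_V(Y,X)d(Y)}{\alpha\,d(X)} .$$
Then $\sum\sqrt{\nu^+\nu^-}=\alpha^{-1}\langle\Delta_V\sqrt\nu,\sqrt\nu\rangle\leq\|A_V\|$, and so $\|\nu^+-\nu^-\|_1\geq2-2\|A_V\|$. By the Hahn-Banach theorem, there is a bounded real function $\eta$ on $I\times I$ with $\nu^+(\eta)-\nu^-(\eta)\geq1$ for all $\nu$.

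Let $\eta_Y\in\End_\D(V\otimes Y)$ act by $\eta(Y,X)$ on the $X$-isotypic part. Extend this to a bounded family $\eta_W\in\End_\D(V\otimes W)$, natural in $W\in\D$. Taking $\nu$ to be a point mass, we get
\begin{equation}\label{drift}
(R^*\otimes1_W)(1_{\overline V}\otimes\eta_W)(R\otimes1_W)-(\overline R^*\otimes1_W)\,\eta_{\overline V\otimes W}\,(\overline R\otimes1_W)\geq\alpha
\end{equation}
for simple $W\in\D$. By naturality it holds for all $W$.

The quantum group $K$ is coamenable \cite{NT}, so its dual has an invariant mean \cite{To}. This is a state $\mathsf m$ on $\prod_WB(H_W)$, the product over irreducible $W\in\C$, such that
$$(\id\otimes\mathsf m)\big((z_{X\otimes W})_W\big)=\mathsf m(z)1_{H_X}\qquad\text{for all }X\in\C .$$
For $W\in\C$ we have $\eta_W\in M_N(\mathbb{C})\otimes B(H_W)\otimes M$. Apply $\mathsf m$ to the middle leg, by slicing with normal functionals on $M$. This operation is $M_N(\mathbb{C})\otimes M$-bimodular, and produces an element $y\in M_N(\mathbb{C})\otimes M$. By invariance, it sends the family $(\eta_{X\otimes W})_W$ to $y$ tensored with $1_{H_X}$.

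Let $X\in\C$ and $\sigma=\sum_pe_p\otimes b_p\in\Hom_\D(\one,X)$. By naturality,
$$\eta_{X\otimes W}(1_V\otimes\sigma\otimes1_W)=(1_V\otimes\sigma\otimes1_W)\eta_W .$$
The morphism $1_V\otimes\sigma\otimes1_W$ has components $\gamma_V(b_p)$, and acts as the identity on $H_W$. Applying $\mathsf m$ gives $y\gamma_V(b_p)=\gamma_V(b_p)y$. The elements $b_p$ span $\B$. So $y_0$ is a scalar, by Proposition \ref{scalar}.

Finally apply $\varphi$ and then $\mathsf m$ to (\ref{drift}). Using Lemma \ref{inv} for the first term, we obtain
$$R^*(1\otimes y_0)R-\overline R^*(y_0\otimes1)\overline R\geq\alpha .$$
The left side vanishes, since $y_0$ is a scalar and $R^*R=\overline R^*\overline R$. This is a contradiction.
\epf

\section{Rotations and Frobenius-Schur indicators}\label{sec:FS}

Below index nine, the graphs $\mathcal A^{(n)}$ agree with $\mathcal A^{(\infty)}$ to arbitrarily large depth. We now exclude this behaviour at a fixed index above $N^2$. Put $Z=V\otimes\overline V$ and $Z_0=\one_0\otimes Z\in\D_0$.

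\begin{Prop}\label{isolated}
For each $q$ there is an integer $n_0$ with the following property. In every finite $A_{N-1}$-category with parameter $q$, there is an $n\leq n_0$ with
$$\dim\Hom_\D(\one_0,Z_0^{\otimes n})>\dim\Hom_\C(\one,Z^{\otimes n}).$$
\end{Prop}
\pf
We may assume that $\alpha$ is algebraic, as otherwise no finite category exists. Put $E=\mathbb{Q}(\alpha)$, and let $\D$ be finite. On the component of $\one_0$, the function $d$ is the Perron-Frobenius eigenvector of $\Delta_V$, normalized by $d(\one_0)=1$. So all dimensions in $\D_0$ lie in $E$.

Let $\nu_n$ be the $n$th Frobenius-Schur indicator of $Z_0$, that is, the trace of the rotation on $\Hom_\D(\one_0,Z_0^{\otimes n})$. For a root of unity $\theta$ put
$$p(\theta)=\frac1{\dim\D_0}\sum_{X}d(X)\dim\Hom_{\D_0}(X,Z_0),$$
where $X$ runs over the simple objects of the Drinfeld centre of $\D_0$ with twist $\theta$. Then $p(\theta)\geq0$ and $p(\theta)\in E$. By \cite[Theorem 4.1]{NS} and the dimension formula following it,
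$$\nu_n=\sum_\theta p(\theta)\theta^n,\qquad\sum_\theta p(\theta)=\alpha^2 .$$
We use the first formula to define $\nu_n$ for $n\leq0$.

Suppose that the inequality in the statement fails for all $n\leq n_0$. Then for $1\leq n\leq n_0$, $\nu_n$ is the indicator of $Z$ in $\C$. This is the trace of an operator whose $n$th power is $1$ and which depends continuously on $q\in(0,1]$. So it is independent of $q$, and
$$\nu_n=\int_{SU(N)}|\mathrm{Trace}(g^n)|^2\,dg=\min(n,N),\qquad1\leq n\leq n_0,$$
where the last equality is classical \cite{DS}.

Let $F(\theta)=\sum_{|n|<n_0}(1-|n|/n_0)\theta^n\geq0$ be the Fej\'er kernel, so that $F(1)=n_0$. For a root of unity $\theta_0\neq1$,
\begin{equation}\label{atoms}
p(\theta_0)\leq\frac1{n_0}\sum_\theta p(\theta)F(\theta/\theta_0)\leq\frac{NF(\theta_0)+\alpha^2+N^2}{n_0}.
\end{equation}
For fixed $\theta_0$ this bound tends to zero as $n_0\to\infty$, and it does not depend on $\D$.

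By (\ref{gauss}) there is an $m$, depending only on $\alpha$, such that $|\mathrm{av}_E(\theta)|\leq1/(8\alpha^2)$ whenever $\theta$ has order greater than $m$. By (\ref{atoms}) we can choose $n_0\geq2$ so that the $\theta\neq1$ of order at most $2m$ have total weight at most $1/8$.

The numbers $\nu_1,\nu_2$ are rational and the weights lie in $E$. Averaging over the Galois group of $E$ therefore gives
$$\nu_n=\sum_\theta p(\theta)\,\mathrm{av}_E(\theta^n),\qquad n=1,2 .$$
Hence $|\nu_n-p(1)|\leq1/4$ for $n=1,2$. This is impossible, since $\nu_1=1$ and $\nu_2=2$.
\epf

\section{The finiteness theorem}\label{sec:main}

\begin{Thm}\label{main}
Let $N\geq3$ and $L>N^2$. Consider the $A_{N-1}$-categories with index in $(N^2,L]$ which are not Temperley-Lieb.
\begin{itemize}
\item[(i)] Their indices form a finite set.
\item[(ii)] The number of their simple objects is bounded by a constant depending only on $N$ and $L$. They have finitely many McKay graphs, and fall into finitely many equivalence classes of multifusion categories.
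\item[(iii)] If $N=3$, the index is $16\cos^4(\pi/7)$, or $(11+3\sqrt{13})/2$, or at least $(109/33)^2$.
\end{itemize}
\end{Thm}
\pf
All these categories are finite by Theorem \ref{NST}. So (i) and (iii) follow from Proposition \ref{discrete}.

For (ii), suppose that $\D_1,\D_2,\ldots$ are such categories and that the number of simple objects tends to infinity. By (i) we may assume that they share the same $q$ and the same $r$. For $W\in\C$, every minimal projection of $\End_{\D_j}(W)$ has trace at least $1$. Hence these $C^*$-algebras have dimension at most $r^2d(W)^2$.

Fix a free ultrafilter $\omega$. Form the ultraproducts of the spaces $\Hom_{\D_j}(W,W')$ for $W,W'\in\C$, and complete with respect to subobjects. This gives an $A_{N-1}$-category $\D_\omega$. By the dimension bound, for each $W$ the algebra $\End_{\D_\omega}(W)$ is isomorphic to $\End_{\D_j}(W)$ for $\omega$-almost all $j$. Likewise, each morphism space has the same dimension in $\D_\omega$ as in $\D_j$, for $\omega$-almost all $j$.

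By Proposition \ref{isolated}, $\D_\omega$ is not Temperley-Lieb. By Theorem \ref{NST}, it is finite. Put $W_n=\bigoplus_{l\leq n}V^{\otimes l}$. The number of simple objects occurring in $W_n$ is the dimension of the centre of $\End(W_n)$. For some $n$, this number is the same for $W_n$ and $W_{n+1}$ in $\D_\omega$. The same is then true in $\D_j$ for $\omega$-almost all $j$. For these $j$, the set of simple summands of $W_n$ is closed under tensoring with $V$, so it contains every simple object. Thus $\D_j$ has as many simple objects as $\D_\omega$, which is a contradiction.

The bound on the number of simple objects also bounds their dimensions, since every simple object lies in some $V^{\otimes l}$ with $l$ at most that number. So only finitely many fusion rules and McKay graphs occur. Each fusion rule has finitely many categorifications, by Ocneanu rigidity \cite{ENO}.
\epf

\begin{Cor}
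Every spherical $A_2$-$C^*$-planar algebra of index greater than nine is either $PTL$ or of finite depth. Below any bound, only finitely many indices and principal graphs occur in the second case. If the index lies in $(9,16\cos^4(\pi/7))$, then the planar algebra is $PTL$.
\end{Cor}

The theorem also has a consequence for quantum groups.

\begin{Cor}
Let $G$ be a compact quantum group of Kac type which is monoidally equivalent to $SU_q(N)$, with $N\geq3$ and $0<q<1$. Then every proper closed quantum subgroup of $G$ is finite, of order bounded in terms of $N$ and $q$.
\end{Cor}
\pf
For a closed quantum subgroup $H$, restriction makes $\mathrm{Rep}\,H$ an $A_{N-1}$-category with $r=1$. Condition (c) holds because in the Kac case both traces are the ordinary trace. By Tannaka-Krein duality, this category is Temperley-Lieb only if $H=G$. Now apply Theorem \ref{main}(ii).
\epf

\noindent\emph{Remark.} None of the hypotheses can be dropped. For $N=2$, the examples of \cite{BH} violate (ii). At $q=1$, every closed subgroup of $SU(N)$ gives a category of index $N^2$. Below nine, the indices of the graphs $\mathcal A^{(n)}$ accumulate. Without sphericality, restriction to the maximal torus gives an infinite example for every $q$.

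\medskip
\noindent\emph{Remark.} The constant in (ii) comes from a compactness argument and is not explicit. The theorem counts categories and graphs. It does not assert that a given category contains only finitely many inequivalent trivalent vertices. Nor does it apply to graph planar algebras with $\dim P_0^{\overline a}>1$, where our argument for the cyclotomicity of the index is not available.

\begin{thebibliography}{99}
\bibitem{Ar1} Y. Arano, Unitary spherical representations of Drinfeld doubles, J. Reine Angew. Math. 742 (2018); arXiv:1410.6238.
\bibitem{Ar2} Y. Arano, Comparison of unitary duals of Drinfeld doubles and complex semisimple Lie groups, Comm. Math. Phys. 351 (2017).
\bibitem{AY} M. Asaeda and S. Yasuda, On Haagerup's list of potential principal graphs of subfactors, Comm. Math. Phys. 286 (2009).
\bibitem{BDKM} J. Bajpai, S. Das, K. S. Kedlaya and J. Mello, On the classification of small cyclotomic integers, arXiv:2609.05853.
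\bibitem{BH} D. Bisch and U. Haagerup, Composition of subfactors: new examples of infinite depth subfactors, Ann. Sci. \'Ecole Norm. Sup. 29 (1996).
\bibitem{CMS} F. Calegari, K. Morrison and N. Snyder, Cyclotomic integers, fusion categories, and subfactors, Comm. Math. Phys. 303 (2011); arXiv:1004.0665.
\bibitem{DS} P. Diaconis and M. Shahshahani, On the eigenvalues of random matrices, J. Appl. Probab. 31A (1994).
\bibitem{ENO} P. Etingof, D. Nikshych and V. Ostrik, On fusion categories, Ann. of Math. 162 (2005).
\bibitem{EPcells} D. E. Evans and M. Pugh, Ocneanu cells and Boltzmann weights for the $SU(3)$ $\mathcal{ADE}$ graphs, M\"unster J. Math. 2 (2009).
\bibitem{EP} D. E. Evans and M. Pugh, $A_2$-planar algebras I, Quantum Topol. 1 (2010); arXiv:0906.4225.
\bibitem{Ga} H. Garland, $p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups, Ann. of Math. 97 (1973).
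\bibitem{KS} L. I. Korogodski and Y. S. Soibelman, Algebras of functions on quantum groups, Part I, Amer. Math. Soc., 1998.
\bibitem{Ku} G. Kuperberg, Spiders for rank 2 Lie algebras, Comm. Math. Phys. 180 (1996).
\bibitem{Lo} J. H. Loxton, On the maximum modulus of cyclotomic integers, Acta Arith. 22 (1972).
\bibitem{Ma} G. A. Margulis, Discrete subgroups of semisimple Lie groups, Springer, 1991.
\bibitem{MOY} H. Murakami, T. Ohtsuki and S. Yamada, Homfly polynomial via an invariant of colored plane graphs, Enseign. Math. 44 (1998).
\bibitem{NT} S. Neshveyev and L. Tuset, Compact quantum groups and their representation categories, Soc. Math. France, 2013.
\bibitem{NY1} S. Neshveyev and M. Yamashita, Categorical duality for Yetter-Drinfeld algebras, Doc. Math. 19 (2014); arXiv:1310.4407.
\bibitem{NY2} S. Neshveyev and M. Yamashita, Poisson boundaries of monoidal categories, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017).
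\bibitem{NS} S.-H. Ng and P. Schauenburg, Frobenius-Schur indicators and exponents of spherical categories, Adv. Math. 211 (2007); arXiv:math/0601012.
\bibitem{Oc} A. Ocneanu, The classification of subgroups of quantum $SU(N)$, Contemp. Math. 294 (2002).
\bibitem{PV} S. Popa and S. Vaes, Representation theory for subfactors, $\lambda$-lattices and $C^*$-tensor categories, Comm. Math. Phys. 340 (2015).
\bibitem{To} R. Tomatsu, Amenable discrete quantum groups, J. Math. Soc. Japan 58 (2006).
\bibitem{VV} S. Vaes and M. Valvekens, Property (T) discrete quantum groups and subfactors with triangle presentations, Adv. Math. 345 (2019); arXiv:1804.04006.
\end{thebibliography}

\end{document}
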